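\documentclass[twoside,12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dvg}{\mathrm{div}\,}

\begin{document}

\title[Generic discreteness of the spectrum]{Generic discreteness of the spectrum of the $p$-Laplacian in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Dirichlet eigenvalue problem for the $p$-Laplace operator, with $p>2$, on smooth bounded planar domains. Using quasiconformal mappings and a Sard theorem for Lipschitz maps, we prove that on a generic domain the whole spectrum is a divergent sequence of simple eigenvalues, the topological degree changes at each of them, and the Fu\v{c}\'{\i}k spectrum has Hausdorff dimension one.
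\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subseteq\R^2$ be a bounded domain, let $p>2$ and consider the problem
\begin{equation}\label{eq:main}
\begin{cases}
-\Delta_p u=\lambda_+(u^+)^{p-1}-\lambda_-(u^-)^{p-1}&\qquad\text{in $\Omega$}\,,\\
u=0&\qquad\text{on $\partial\Omega$}\,.
\end{cases}
\end{equation}
The pairs $(\lambda_+,\lambda_-)$ for which \eqref{eq:main} has a nontrivial solution in $W^{1,p}_0(\Omega)$ form the \emph{Fu\v{c}\'{\i}k spectrum} $\Sigma(\Omega)$, while
\[
\sigma(\Omega)=\{\lambda\in\R:\ (\lambda,\lambda)\in\Sigma(\Omega)\}
\]
is the set of all eigenvalues of $-\Delta_p$. An eigenvalue is \emph{simple} if its eigenfunctions are proportional.

These two sets govern the equations whose lower order term has growth $p-1$. The nonlinear Fredholm alternative \cite{FNSS}, extended to measure data in \cite{CD1}, requires $\lambda\notin\sigma(\Omega)$. The a priori bound used by \textsc{Colturato} and \textsc{Degiovanni} \cite{CD2} for jumping problems requires $(\lambda_+,\lambda_-)\notin\Sigma(\Omega)$, which they verify when the jump crosses the first eigenvalue $\lambda_1$. Our purpose is to determine how large $\sigma$ and $\Sigma$ are, at all levels, for a typical domain.

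Assume that $\Omega$ is of class $C^\infty$, fix $k\in\{3,4,\dots,\infty\}$ and denote by $\cE$ the set of injective maps $h\in C^k(\overline\Omega;\R^2)$ with $\det Dh>0$. It is open in $C^k(\overline\Omega;\R^2)$, hence a Baire space. Our main result is the following.

\begin{thm}\label{thm:main}
For every $\Lambda>0$ there is an open and dense subset $\mathcal O_\Lambda$ of $\cE$ such that, if $h\in\mathcal O_\Lambda$, the set $\sigma(h(\Omega))\cap[0,\Lambda]$ is finite and consists of simple eigenvalues.

In particular, for $h$ in the residual set $\mathcal O=\bigcap_{n\geq1}\mathcal O_n$, the whole spectrum of $-\Delta_p$ on $h(\Omega)$ is a sequence
\[
\lambda_1<\lambda_2<\lambda_3<\cdots\to+\infty
\]
of simple eigenvalues.
\end{thm}

The same analysis gives two further results.

\begin{thm}\label{thm:fucik}
For $h$ in a residual subset of $\cE$, the set $\Sigma(h(\Omega))$ has Hausdorff dimension one.
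\end{thm}

\begin{thm}\label{thm:degree}
If $h\in\mathcal O$, the degree of $-\Delta_pu-\lambda|u|^{p-2}u$ on the unit ball of $W^{1,p}_0(h(\Omega))$ changes whenever $\lambda$ crosses an eigenvalue.
\end{thm}

Thus, on a generic domain, the Fredholm alternative solves the Dirichlet problem for $-\Delta_pu=\lambda|u|^{p-2}u+\mu$ for every bounded measure $\mu$ and every $\lambda$ outside a discrete set. The a priori bound of \cite{CD2} holds outside a set of pairs of dimension one. Moreover, the change of degree required by the global bifurcation argument of \cite{Ra}, proved at $\lambda_1$ in \cite{dPM}, occurs at every eigenvalue.

When $p=2$ the spectrum is always discrete, and generic simplicity is due to \textsc{Micheletti} \cite{Mi} and \textsc{Uhlenbeck} \cite{Uh}. Still for $p=2$, the Fu\v{c}\'{\i}k spectrum of a generic domain was studied in \cite{Da,Pi}.

When $p\neq2$, it is known that $\lambda_1$ is simple and isolated \cite{An,Li}, that there is a divergent sequence of minimax eigenvalues \cite{GP}, and that $\Sigma$ has a first nontrivial curve \cite{CFG}. The problem of bounding the size of the spectrum goes back to \cite{FNSS}. \textsc{Bobkov} \cite{Bo} has recently found eigenvalues outside the minimax sequence, and records that neither discreteness nor countability is known. Finiteness holds on finite graphs \cite{Co}, while discreteness fails for a subhomogeneous variant on disconnected sets \cite{BF}. To our knowledge, for $p\neq 2$ no domain of dimension greater than one was known to have a countable spectrum, or even a spectrum containing no half-line. Our results do not cover $p<2$, higher dimensions, or a prescribed domain such as the disc.

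We follow the transversality scheme of \cite{Uh}, but the Sard--Smale theorem is not available. The linearized operator degenerates where $\nabla u=0$, and it acts on a weighted space which depends on $u$. For positive solutions this space was studied in \cite{Ta,DS}. For sign changing solutions one must also deal with the points where $u$ and $\nabla u$ vanish together.

In Section~\ref{sect:doubling} we prove a doubling inequality for $|\nabla u|$. We combine the Beltrami equation of \cite{BI,Ma} with an argument in the spirit of \cite{HW}. In Section~\ref{sect:poincare} we deduce a weighted Poincar\'e inequality. In Section~\ref{sect:linear} we show that the linearized operator is Fredholm and has the unique continuation property. In Section~\ref{sect:sard} we replace the implicit function theorem by a study of the secants to the set of solutions. Section~\ref{sect:proof} contains the proofs of the three theorems.

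\section{A doubling property}\label{sect:doubling}
For $h\in\cE$ and $\tau>0$, set $J_h=\det Dh$, $G_h=J_h^{2/p}(Dh^tDh)^{-1}$ and
\[
a_h(x,\xi)=(G_h\xi\cdot\xi)^{\frac{p-2}2}G_h\xi\,,\qquad
f_\tau(s)=(s^+)^{p-1}-\tau(s^-)^{p-1}\,.
\]
Since $p>2$, both $a_h$ and $f_\tau$ are of class $C^1$. Let $\omega=(h,\tau,\lambda)$ with $\lambda>0$ and let $u\in W^{1,p}_0(\Omega)$. Then $u\circ h^{-1}$ solves \eqref{eq:main} on $h(\Omega)$, with $(\lambda_+,\lambda_-)=(\lambda,\tau\lambda)$, if and only if
\begin{equation}\label{eq:F}
\mathcal F(\omega,u)\psi:=\int_\Omega\bigl[a_h(x,\nabla u)\cdot\nabla\psi-\lambda J_hf_\tau(u)\psi\bigr]=0
\end{equation}
for all $\psi\in W^{1,p}_0(\Omega)$. We denote by $\cS$ the set of $z=(\omega,u)$ satisfying \eqref{eq:F} and $\|u\|_p=1$.

Solutions are bounded, as $p>2$. By \cite{Lb} they belong to $C^{1,\alpha}(\overline\Omega)$, with locally uniform bounds. We endow $\cS$ with the product topology, using the $C^1$ norm for $u$. Since $\lambda\max\{1,\tau\}\geq\lambda_1(h(\Omega))$, we have:
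\begin{itemize}
\item[$(P)$] \emph{if $z_n\in\cS$, $h_n\to h$ in $\cE$, $\tau_n\to\tau>0$ and $(\lambda_n)$ is bounded, then a subsequence of $(z_n)$ converges in $\cS$.}
\end{itemize}

In this section and in the next one, we fix a compact set $\cK\subseteq\cS$. Unless otherwise stated, constants depend only on $p$, $\Omega$ and $\cK$. We write $B_r=B(0,r)$.

For $z\in\cK$, we read $u\circ h^{-1}$ in charts defined on $B_3$, and still call it $u$. Interior charts are similarities. Boundary charts are defined on the upper half of $B_3$ and are given, up to a dilation, by the arc length and the distance from the boundary. In these coordinates the Euclidean metric is diagonal and Lipschitz continuous. We extend it evenly to $B_3$, while we extend $u$ and the right hand side oddly. The charts can be chosen of uniform size and such that the images of $B_1$ cover $h(\overline\Omega)$. In each of them $u\in C^1(B_3)$ satisfies
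\begin{equation}\label{eq:local}
-\dvg V=F\,,\qquad V=(G\nabla u\cdot\nabla u)^{\frac{p-2}2}G\nabla u\,,
\end{equation}
where $G$ is symmetric, $G$ and $F$ are Lipschitz continuous, and
\begin{gather*}
C^{-1}I\leq G\leq CI\,,\qquad|\nabla G|\leq C\,,\\
C^{-1}|u|^{p-1}\leq|F|\leq C|u|^{p-1}\,,\qquad|\nabla F|\leq C|u|^{p-2}(|u|+|\nabla u|)\,.
\end{gather*}
For $x\in B_2$ and $0<r\leq1$, set
\[
M(x,r)=\sup_{B(x,r)}|\nabla u|\,.
\]

\begin{lem}\label{lem:lower}
We have $r|u|^{p-1}\leq CM(x,r)^{p-1}$ in $B(x,r)$.
\end{lem}
\begin{proof}
This is clear if $|u(x)|\leq2rM(x,r)$. Otherwise $|u|$ is comparable with $|u(x)|$ in $B(x,r)$, and $F$ has constant sign there. The divergence theorem then gives $r^2|u(x)|^{p-1}\leq CrM(x,r)^{p-1}$.
\end{proof}

If $M(x,r)>0$, the function
\begin{equation}\label{eq:U}
U(y)=\frac{u(x+ry)-u(x)}{rM(x,r)}
\end{equation}
satisfies in $B_1$ an equation of the form \eqref{eq:local}. By Lemma~\ref{lem:lower}, its data $\tilde G,\tilde F$ obey
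\begin{equation}\label{eq:data}
|\tilde F|\leq C\,,\qquad|\nabla\tilde F|+|\nabla\tilde G|\leq Cr\,.
\end{equation}
The interior $C^{1,\alpha}$ estimate \cite{To,Lb} and the usual difference quotient estimate yield
\begin{equation}\label{eq:reg}
\|\nabla U\|_{C^{\alpha}(B_{3/4})}+\bigl\||\nabla U|^{\frac{p-2}2}\nabla U\bigr\|_{W^{1,2}(B_{3/4})}\leq C\,.
\end{equation}
In the same way, $V\in W^{1,2}_{loc}(B_3)$ and $u\in W^{2,2}_{loc}(\{\nabla u\neq0\})$.

\begin{thm}\label{thm:doubling}
For every $z\in\cK$ and in every chart, we have
\[
0<M(x,2r)\leq CM(x,r)\qquad\text{for all $x\in B_2$ and $0<r\leq1/2$}\,.
\]
\end{thm}
\begin{proof}
\emph{Step 1: a Beltrami equation.} Where $\nabla u\neq0$, we have $DV=AS+E$. Here $S=D^2u$, $|E|\leq C|V|$, and $A$ is symmetric and positive definite with bounded ratio of eigenvalues. Therefore
\[
|AS|^2\leq C|A^{1/2}SA^{1/2}|^2=C\bigl[(\mathrm{tr}\,AS)^2-2\det AS\bigr]\,.
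\]
Since $\mathrm{tr}\,DV=-F$, Young's inequality gives a constant $K>2$ such that
\[
|DV|^2\leq-K\det DV+C(F^2+|V|^2)\,.
\]
This also holds a.e. on $\{V=0\}$, where $DV=0$. In complex notation, $W=V_1-iV_2$ satisfies
\[
|DV|^2=2(|\partial W|^2+|\bar\partial W|^2)\,,\qquad-\det DV=|\partial W|^2-|\bar\partial W|^2\,.
\]
Hence there are measurable functions $\mu$ and $b$ with
\[
\bar\partial W=\mu\,\partial W+b\,,\qquad|\mu|^2\leq\frac{K-2}{K+2}\,,\qquad|b|\leq C(|u|^{p-1}+|W|)\,.
\]

Fix $x\in B_2$ and extend $\mu$ by zero. Let $\chi$ be a quasiconformal homeomorphism of the plane with $\bar\partial\chi=\mu\,\partial\chi$ and $\chi(x)=0$. Set
\[
\Psi=\chi^{-1}\,,\qquad\delta(\rho)=\max_{|\zeta|\leq\rho}|\Psi(\zeta)-x|\,.
\]
We recall from \cite[Chapters 3 and 5]{AIM} that composition with $\Psi$ preserves $W^{1,2}_{loc}$, with the chain rule. Moreover, by quasisymmetry and higher integrability, there is $q>2$ such that
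\begin{gather}
\label{eq:qs}
B(x,\delta(\rho)/C)\subseteq\Psi(B_\rho)\,,\qquad
C^{-1}t^{1/C}\leq\frac{\delta(t\rho)}{\delta(\rho)}\leq Ct^C\quad\text{for $t\geq1$}\,,\\
\notag
\Bigl(\rho^{-2}\int_{B_\rho}|D\Psi|^q\Bigr)^{1/q}\leq C\,\frac{\delta(\rho)}\rho\,.
\end{gather}
By H\"older's inequality, it follows that
\begin{equation}\label{eq:riesz}
\sup_{\zeta_0}\int_{B_\rho}\frac{|D\Psi(\zeta)|}{|\zeta-\zeta_0|}\leq C\delta(\rho)\,.
\end{equation}

Define $R$ by $\delta(R)=R_0$, where $R_0<1$ is a small constant to be chosen. For $\rho\leq R$, set
\[
m(\rho)=\max_{|\zeta|\leq\rho}|W(\Psi(\zeta))|\,,\qquad c=|u(x)|^{p-1}\,.
\]
By \eqref{eq:riesz}, the oscillation of $u\circ\Psi$ on $B_\rho$ is at most $C\delta(\rho)m(\rho)^{1/(p-1)}$. The chain rule gives $\bar\partial(W\circ\Psi)=(b\circ\Psi)\,\overline{\partial\Psi}$. Taking into account also Lemma~\ref{lem:lower}, we get
\begin{equation}\label{eq:dbar}
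|\bar\partial(W\circ\Psi)(\zeta)|\leq C\bigl(c+m(|\zeta|)\bigr)|D\Psi(\zeta)|\,,\qquad c\,\delta(\rho)\leq Cm(\rho)\,.
\end{equation}

\emph{Step 2: a three circles inequality.} We claim that there are constants $C_0$ and $n_0$ such that
\begin{equation}\label{eq:three}
\mathcal M:=\max_{\rho\leq s\leq R}\frac{m(s)}{s^n}\leq C_0\Bigl(\frac{m(\rho)}{\rho^n}+\frac{m(R)}{R^n}\Bigr)
\end{equation}
for all $0<\rho<R$ and all integers $n\geq n_0$.

On the annulus $\{\rho<|\zeta|<R\}$, consider $g=\zeta^{-n}\,W\circ\Psi$. Let $T$ be the Cauchy transform of $\bar\partial g$, extended by zero outside the annulus. Then $T$ is continuous. By \eqref{eq:qs}--\eqref{eq:dbar}, if $n_0$ is large enough, we have
\[
|T|\leq Cc\sum_{j\geq0}\frac{\delta(2^{j+1}\rho)}{(2^j\rho)^{n}}+CR_0\mathcal M
\leq C\,\frac{m(\rho)}{\rho^n}+CR_0\mathcal M\,,
\]
with $C$ independent of $n$. Since $g-T$ is holomorphic, the maximum principle gives
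\[
\sup|g|\leq\frac{m(\rho)}{\rho^n}+\frac{m(R)}{R^n}+2\sup|T|\,.
\]
Moreover $\mathcal M\leq\max\{\rho^{-n}m(\rho),\sup|g|\}$. If $R_0$ is small enough, \eqref{eq:three} follows.

\emph{Step 3: conclusion.} By \eqref{eq:qs}, there is a constant $r_0>0$ with $B(x,r_0)\subseteq\Psi(B_{R/2})$. Suppose that, for some $L$,
\begin{equation}\label{eq:L}
0<M(x,1)\leq LM(x,r_0)\,.
\end{equation}
Then $m(R)\leq L_1m(R/2)$, where $L_1=CL^{p-1}$. Choose $n\geq n_0$ with $2^n\geq2C_0L_1$, and let $\rho\leq R/2$. Taking $s=R/2$ in \eqref{eq:three}, we get $R^{-n}m(R)\leq\rho^{-n}m(\rho)$. Taking then $s=2\rho$, we get
\[
m(2\rho)\leq2^{n+1}C_0\,m(\rho)\,.
\]
Since $|W|$ is comparable with $|\nabla u|^{p-1}$, from \eqref{eq:qs} and \eqref{eq:L} we infer that $M(x,2r)\leq C(L)M(x,r)$ for all $r\leq1/2$.

In particular, if $\nabla u$ vanishes near $x$, then it vanishes in $B(x,r_0)$. Since $\Omega$ is connected and $u\neq0$, the gradient vanishes on no nonempty open set. Hence, for every $r>0$, the lower semicontinuous function
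\[
(z,x)\mapsto\sup_{\Omega\cap B(x,r)}|\nabla u|
\]
has a positive minimum on $\cK\times\overline\Omega$. It follows that \eqref{eq:L} holds with $L$ independent of $z$, of the chart and of $x$.
\end{proof}

\section{A weighted Poincar\'e inequality}\label{sect:poincare}
We keep the notation of the previous section and set $w=|\nabla u|^{p-2}$.

\begin{lem}\label{lem:blow}
Let $U_n$ be defined by \eqref{eq:U}, for some $z_n\in\cK$, some charts, $x_n\in B_2$ and $r_n\to0$. Up to a subsequence, $(U_n)$ converges in $C^1_{loc}(\R^2)$ to a nonconstant function $U$, and the right hand sides converge locally uniformly to a constant $F_0$. Moreover:
\begin{itemize}
\item[$(a)$] if $F_0=0$, the critical points of $U$ are isolated;
\item[$(b)$] if $F_0\neq0$, then $(|\nabla U_n|^{2-p})$ is eventually bounded in $L^1(B_1)$.
\end{itemize}
\end{lem}
\begin{proof}
By Theorem~\ref{thm:doubling}, estimates like \eqref{eq:data} and \eqref{eq:reg} hold for $U_n$ on every fixed disc. This gives the convergence, and the limit matrix is constant.

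If $F_0=0$, then $U$ is $p$-harmonic after a linear change of variables. A nonconstant planar $p$-harmonic function has isolated critical points \cite{BI,Ma}.

If $F_0\neq0$, the equation gives, for large $n$ and a.e. in $B_1$,
\[
\frac{|F_0|}2\leq C|\nabla U_n|^{\frac{p-2}2}\Bigl(1+\bigl|D(|\nabla U_n|^{\frac{p-2}2}\nabla U_n)\bigr|\Bigr)\,.
\]
Then $(b)$ follows from \eqref{eq:reg}.
\end{proof}

We say that a disc $D\subseteq B(x,r)$ is \emph{$\varepsilon$-good in $B(x,r)$} if its radius is at least $\varepsilon r$ and $|\nabla u|\geq\varepsilon M(x,r)$ on $D$. By Theorem~\ref{thm:doubling} and \eqref{eq:reg}, there is a constant $\varepsilon_0>0$ such that every $B(x,r)$ contains an $\varepsilon_0$-good disc.

\begin{prop}\label{prop:crit}
For every $z\in\cS$, the set $\{\nabla u=0\}$ is negligible, and the compact set
\[
Z_z=\{x\in\overline\Omega:\ u(x)=0\,,\ \nabla u(x)=0\}
\]
is totally disconnected. In particular, $\Omega\setminus Z_z$ is connected and $\nabla u\neq0$ on an open and dense subset of $\partial\Omega$.
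\end{prop}
\begin{proof}
Because of the good discs, $\{\nabla u=0\}$ has no point of density one. If we apply Lemma~\ref{lem:blow} at a fixed point of $Z_z$, then $F_0=0$. Hence, in the chart, arbitrarily small circles around that point contain no critical point of $u$. Finally, a compact totally disconnected set does not separate a planar domain \cite[Chapter IV]{HuW}.
\end{proof}

We denote by $\phi_D$ the mean value of $\phi$ on $D$.

\begin{lem}\label{lem:good}
For every $\varepsilon>0$ there are $C_\varepsilon,r_\varepsilon>0$ such that
\[
M(x,r)^{p-2}|\phi_D-\phi_{D'}|^2\leq C_\varepsilon\int_{B(x,r)}w|\nabla\phi|^2
\]
whenever $x\in B_2$, $r\leq r_\varepsilon$, the discs $D,D'$ are $\varepsilon$-good in $B(x,r)$ and $\phi$ is Lipschitz continuous.
\end{lem}
\begin{proof}
Otherwise, after rescaling, we find $U_n$ as in Lemma~\ref{lem:blow}, $\varepsilon$-good discs $D_n,D_n'\subseteq B_1$ and functions $\phi_n$ such that
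\[
|(\phi_n)_{D_n}-(\phi_n)_{D'_n}|=1\,,\qquad\int_{B_1}|\nabla U_n|^{p-2}|\nabla\phi_n|^2\to0\,.
\]
If $F_0\neq0$, the Cauchy--Schwarz inequality gives $\nabla\phi_n\to0$ in $L^1(B_1)$. If $F_0=0$, remove from $B_1$ small closed discs around the finitely many critical points of $U$ in $\overline{B_1}$. We obtain a Lipschitz domain which eventually contains $D_n$ and $D_n'$, and on which $\nabla\phi_n\to0$ in $L^2$. Both cases contradict the usual Poincar\'e inequality.
\end{proof}

We now return to $\Omega$ and set
\[
\|\phi\|_z^2=\int_\Omega|\nabla u|^{p-2}|\nabla\phi|^2\,.
\]

\begin{thm}\label{thm:approx}
For every small $r>0$, there is a finite dimensional subspace $\mathcal Y_r$ of $C^\infty_c(\Omega)$ with the following property. If $z\in\cK$ and $\phi\in C^\infty_c(\Omega)$, there exists $\psi\in\mathcal Y_r$ such that
\[
\|\psi\|_z\leq C\|\phi\|_z\,,\qquad\int_\Omega(w+|u|^{p-2})|\phi-\psi|^2\leq Cr\|\phi\|_z^2\,,
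\]
where $C$ is independent of $r$.
\end{thm}
\begin{proof}
We first work in a chart, extending $\phi$ oddly if it is a boundary chart. Let $x\in B_{3/2}$ and let $D_0$ be $\varepsilon_0$-good in $B(x,r)$. Given $y\in B(x,r)$, set $r_j=2^{1-j}r$ and, for $j\geq1$, choose an $\varepsilon_0$-good disc $D_j$ in $B(y,r_j)$. By Theorem~\ref{thm:doubling}, there is a constant $\varepsilon$ such that $D_j$ and $D_{j+1}$ are $\varepsilon$-good in $B(y,r_j)$ for all $j\geq0$. Since $\phi_{D_j}\to\phi(y)$, Lemma~\ref{lem:good} gives
\[
|\phi(y)-\phi_{D_0}|\leq C\sum_{j\geq0}M(y,r_j)^{-\frac{p-2}2}\Bigl(\int_{B(y,r_j)}w|\nabla\phi|^2\Bigr)^{1/2}\,.
\]
By Lemma~\ref{lem:lower} we have $|u(y)|^{p-2}\leq Cr_j^{-1}M(y,r_j)^{p-2}$, whence
\[
w(y)+r|u(y)|^{p-2}\leq C2^jM(y,r_j)^{p-2}\,.
\]
Since $\sum_j2^{j/2}r_j\leq Cr$, Minkowski's inequality and Fubini's theorem yield
\[
\int_{B(x,r)}(w+r|u|^{p-2})|\phi-\phi_{D_0}|^2\leq Cr^2\int_{B(x,3r)}w|\nabla\phi|^2\,.
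\]
If $x$ lies on the axis of a boundary chart, the weights are even and $\phi$ is odd. In this case $\phi_{D_0}$ can be replaced by $0$.

The changes of variables are uniformly bi-Lipschitz. Hence, for every $x\in\overline\Omega$ and small $r$, there is $t\in\R$ such that
\begin{equation}\label{eq:poinc}
\int_{\Omega\cap B(x,3r)}(w+r|u|^{p-2})|\phi-t|^2\leq Cr^2\int_{\Omega\cap B(x,Cr)}w|\nabla\phi|^2\,,
\end{equation}
with $t=0$ if $B(x,3r)\not\subseteq\Omega$.

Take a maximal $r/2$-separated set $\{x_i\}$ in $\overline\Omega$, and a partition of unity on $\overline\Omega$ with $\eta_i\in C^\infty_c(B(x_i,r))$ and $|\nabla\eta_i|\leq C/r$. Let $\mathcal Y_r$ be spanned by the $\eta_i$ with $B(x_i,3r)\subseteq\Omega$. Set $\psi=\sum t_i\eta_i$, where $t_i$ is given by \eqref{eq:poinc} at $x_i$. The estimate of $\phi-\psi$ follows by summation. If $B(x_i,r)$ meets $B(x_j,r)$, then \eqref{eq:poinc} gives
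\[
|t_i-t_j|^2\int_{\Omega\cap B(x_i,r)}w\leq Cr^2\int_{\Omega\cap B(x_i,Cr)}w|\nabla\phi|^2\,.
\]
Since $\nabla\psi=\sum_j(t_j-t_i)\nabla\eta_j$, the estimate of $\|\psi\|_z$ also follows.
\end{proof}

\section{The linearized operator}\label{sect:linear}
For $z\in\cS$, the open set $\cR_z=\{x\in\Omega:\nabla u(x)\neq0\}$ has full measure. Let $H_z$ be the closure of $C^\infty_c(\Omega)$ in the Hilbert space
\[
\Bigl\{\phi\in W^{1,2}_{loc}(\cR_z):\ \|\phi\|_z^2+\int_\Omega(w+|u|^{p-2})\phi^2<+\infty\Bigr\}\,.
\]
It contains $W^{1,2}_0(\Omega)$. Since $\|\ \|_z$ is a norm on the finite dimensional space $\mathcal Y_r$, Theorem~\ref{thm:approx} extends to all $\phi\in H_z$. It also shows that $\|\ \|_z$ is an equivalent norm on $H_z$.

\begin{lem}\label{lem:comp}
Let $z_n\to z$ in $\cS$ and let $\phi_n\in H_{z_n}$ with $\|\phi_n\|_{z_n}\leq1$. Then $(|u_n|^{p-2}\phi_n^2)$ is equi-integrable. Moreover, up to a subsequence, $(\phi_n)$ converges to some $\phi\in H_z$, weakly in $W^{1,2}_{loc}(\cR_z)$ and a.e. in $\Omega$.
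\end{lem}
\begin{proof}
Apply Theorem~\ref{thm:approx} with $\cK=\{z\}\cup\{z_n:n\geq1\}$, and let $\psi_{n,r}\in\mathcal Y_r$ correspond to $\phi_n$. The norms $\|\ \|_{z_n}$ converge to $\|\ \|_z$ on $\mathcal Y_r$. Hence, for fixed $r$, the sequence $(\psi_{n,r})$ is bounded in $C^1(\overline\Omega)$. Thus the sequence $(w_n+|u_n|^{p-2})^{1/2}\phi_n$ lies within $C\sqrt r$, in $L^2$, of a bounded subset of $L^\infty$. This gives the equi-integrability and the convergence to some $\phi$.

If $\psi_r$ is a limit point of $(\psi_{n,r})$, then $\|\psi_r\|_z\leq C$. By Fatou's lemma,
\[
\int_\Omega(w+|u|^{p-2})|\phi-\psi_r|^2\leq Cr\,.
\]
Letting $r\to0$ and using weak compactness in $H_z$, we get $\phi\in H_z$.
\end{proof}

Define on $H_z$ the symmetric form
\[
Q_z(\phi,\psi)=\int_\Omega\bigl[D_\xi a_h(x,\nabla u)\nabla\phi\cdot\nabla\psi-\lambda J_hf_\tau'(u)\phi\psi\bigr]\,.
\]
The first term is coercive, while the second one is compact by Lemma~\ref{lem:comp}. Hence $Q_z$ defines a Fredholm operator of index zero from $H_z$ to its dual. By homogeneity, its kernel $N_z$ contains $u$. We say that $z$ is \emph{nondegenerate} if $N_z=\R u$.

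For $\dot\omega=(Y,\dot\tau,\dot\lambda)\in C^k(\overline\Omega;\R^2)\times\R^2$, set $|\dot\omega|=\|Y\|_{C^1}+|\dot\tau|+|\dot\lambda|$ and
\[
\cB_z(\dot\omega,\psi)=\frac d{dt}\Big|_{t=0}\mathcal F(\omega+t\dot\omega,u)\psi=\int_\Omega(E\cdot\nabla\psi+e\psi)\,.
\]
Here $|E|\leq C|\dot\omega||\nabla u|^{p-1}$ and $|e|\leq C|\dot\omega||u|^{p-1}$, so that $\cB_z(\dot\omega,\cdot)$ is continuous on $H_z$. We write $\cB_z(Y,\psi)$ when $\dot\omega=(Y,0,0)$.

In the next lemma we remove the zero order term by a positive solution, as in \cite{Al}. Then we adapt the $\log\log$ estimate of \cite{VM} for mappings of finite distortion.

\begin{lem}\label{lem:uc}
Let $O\subseteq\R^2$ be a domain. Let $w\geq0$ and $c$ be bounded, with $1/w\in L^q_{loc}(O)$ for some $q>1$. Let $A$ be symmetric and measurable, with $C^{-1}wI\leq A\leq CwI$. Assume that $\phi$ is locally a limit of smooth functions in the norm $(\int w|\nabla\phi|^2+\phi^2)^{1/2}$, and that
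\[
\dvg(A\nabla\phi)+c\phi=0\qquad\text{in $O$}\,.
\]
If $\phi$ vanishes on a nonempty open set, then $\phi=0$.
\end{lem}
\begin{proof}
It is enough to prove the assertion on a small disc $D$ around any given point. The H\"older and Sobolev inequalities give
\[
\|\eta\|_{2q}^2\leq C\|1/w\|_{L^q(D)}\int_Dw|\nabla\eta|^2\qquad\text{for all $\eta\in C^\infty_c(D)$}\,.
\]
Since $2q>2$, the truncation method of \cite{St} applies. It shows that $\phi$ is locally bounded. It also shows that the solution of $-\dvg(A\nabla\xi)=g$, in the closure of $C^\infty_c(D)$, satisfies $\|\xi\|_\infty\leq C|D|^{1-1/q}\|g\|_\infty$. If $D$ is small, the contraction principle provides $v=1+\xi$ with $|\xi|\leq1/2$ and $\dvg(A\nabla v)+cv=0$.

Then $\chi=\phi/v$ is locally a limit of smooth functions $\chi_j$ in the same norm, and $\sigma=v^2A\nabla\chi$ has zero divergence. Let $\psi\in W^{1,2}_{loc}(D)$ satisfy $\nabla\psi=(-\sigma_2,\sigma_1)$. The map $\Phi=(\chi,\psi)$ belongs to $W^{1,1}_{loc}$ and satisfies
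\begin{equation}\label{eq:dist}
J:=\det D\Phi=\sigma\cdot\nabla\chi\,,\qquad|D\Phi|^2\leq CJ/w\,.
\end{equation}
Adding a constant to $\psi$, we may assume that $\Phi=0$ on a nonempty open subset of $D$.

Let $\kappa\in C_c(]0,1/2[)$, with $0\leq\kappa\leq1$, be nondecreasing on $]0,1/4]$. Set
\[
\gamma(t)=\frac{\kappa(t)}{t|\log t|}\,,\qquad\theta(t)=\int_0^ts\gamma(s)^2\,ds\,,
\]
with $\gamma$ extended by zero. For $t\leq1/4$ we have $\theta(t)\leq\kappa(t)^2/|\log t|$. Hence $\theta(t)/t\leq\gamma(t)+C$ for all $t>0$, with $C$ independent of $\kappa$. The form $\beta=\theta(|y|)|y|^{-2}(y_1dy_2-y_2dy_1)$ satisfies $d\beta=\gamma(|y|)^2dy_1\wedge dy_2$. Therefore, if $\eta\in C^\infty_c(D)$ and $\eta\geq0$,
\[
I:=\int_D\eta^2\gamma(|\Phi|)^2J=-\int_Dd(\eta^2)\wedge\Phi^*\beta\,.
\]
Indeed, this identity holds for the $W^{1,2}$ maps $(\chi_j,\psi)$, whose differentials and Jacobians converge in $L^1$ on the support of $\eta$. From \eqref{eq:dist} and $1/w\in L^1_{loc}$ we infer that
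\[
\int_D\eta\,\gamma(|\Phi|)|D\Phi|\leq C\sqrt I\,,\qquad I\leq C\sqrt I+C\,.
\]
So the function $\int_0^{|\Phi|}\gamma(t)\,dt$ has its gradient bounded in $L^1_{loc}(D)$, uniformly in $\kappa$. Since it vanishes on a fixed open set, it is itself bounded in $L^1_{loc}(D)$. On the other hand, as $\kappa$ increases to $1$, it tends to $+\infty$ wherever $\Phi\neq0$. Hence $\Phi=0$ a.e. in $D$.
\end{proof}

In the next statement and in its proof, all functions are transported to $h(\Omega)$ and keep their names. Let $D$ be a small disc, centered at a boundary point, such that $\nabla u\neq0$ on $\overline D\cap h(\overline\Omega)$. Such discs exist by Proposition~\ref{prop:crit}. Set $\Gamma=D\cap\partial h(\Omega)$, and let $\nu$ be the outer normal. By Schauder theory, $u$ and the elements of $N_z$ are of class $C^2$ up to $\Gamma$.

\begin{thm}\label{thm:cauchy}
The following assertions hold:
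\begin{itemize}
\item[$(a)$] if $\psi\in N_z$ and $\partial_\nu\psi=0$ on $\Gamma$, then $\psi=0$;
\item[$(b)$] if $v$ solves the same problem as $u$ and $\partial_\nu v=\partial_\nu u$ on $\Gamma$, then $v=u$;
\item[$(c)$] if $\psi\in N_z$ and $X\in C^\infty_c(D;\R^2)$, then
\[
\cB_z(X\circ h,\psi)=-(p-1)\int_\Gamma|\partial_\nu u|^{p-2}\,\partial_\nu u\,\partial_\nu\psi\,X\cdot\nu\,.
\]
\end{itemize}
\end{thm}
\begin{proof}
To simplify the notation, we write $\Omega$ for $h(\Omega)$. Following \cite{DS}, we first show that
\begin{equation}\label{eq:DS}
|\nabla u|^{\frac32-p}\in L^1_{loc}(\Omega\setminus Z_z)\,.
\end{equation}
A difference quotient $u_\delta$ of $u$ is bounded and locally satisfies $-\dvg(A_\delta\nabla u_\delta)=F_\delta$, where $A_\delta$ and $F_\delta$ are bounded and $A_\delta\geq C^{-1}wI$. Testing with $\eta^2u_\delta(\varepsilon+|u_\delta|)^{-1/2}$, where $\eta\in C^\infty_c(\Omega)$, we get
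\[
\int_\Omega\eta^2(\varepsilon+|u_\delta|)^{-1/2}\,w|\nabla u_\delta|^2\leq C\,.
\]
By Fatou's lemma, $\eta^2|\nabla u|^{p-5/2}|D^2u|^2$ is integrable on $\cR_z$. Since $|u|^{p-1}\leq C|\nabla u|^{p-2}|D^2u|$ on $\cR_z$, assertion \eqref{eq:DS} follows. Thus $1/w\in L^q_{loc}(\Omega\setminus Z_z)$ with $q=(p-3/2)/(p-2)>1$.

Now let $O=(\Omega\setminus Z_z)\cup D$, which is connected. In case $(a)$, extend $\psi$ by zero and set $A=I$, $w=1$, $c=0$ outside $\Omega$. The extension is a weak solution in $O$, and Lemma~\ref{lem:uc} applies. In case $(b)$ we argue in the same way with $v-u$. It solves a linear equation whose matrix is comparable with $(|\nabla u|+|\nabla v|)^{p-2}I\geq wI$.

To prove $(c)$, extend $u$ to a $C^2$ function on $D$. Let $h_t=\mathrm{id}+tX$ and let $\eta\in C^\infty_c(D)$ be equal to $1$ near the support of $X$. A change of variables gives
\[
\mathcal F\bigl((h_t,\tau,\lambda),u\circ h_t\bigr)(\eta\psi)=\int_{h_t(\Omega)}\bigl[-\Delta_pu-\lambda f_\tau(u)\bigr]\,(\eta\psi)\circ h_t^{-1}=O(t^2)\,,
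\]
because only $h_t(\Omega)\setminus\Omega$ contributes to the integral. Differentiating at $t=0$, we get $\cB_z(X,\psi)=-Q_z(X\cdot\nabla u,\psi)$, where $Q_z$ denotes the same integral as before. An integration by parts concludes the proof.
\end{proof}

\section{A result of Sard type}\label{sect:sard}
For $z,z'\in\cS$, we set
\[
d(z,z')=|\omega-\omega'|+\|u-u'\|_z+\|u-u'\|_{z'}\,.
\]
This is positive if $z\neq z'$; no triangle inequality will be needed. If $P$ is a finite dimensional subspace of $C^k(\overline\Omega;\R^2)\times\R^2$, let $T_z(P)$ be the space of $(\dot\omega,\phi)\in P\times H_z$ such that
\[
Q_z(\phi,\cdot)+\cB_z(\dot\omega,\cdot)=0\quad\text{on $H_z$}\,,\qquad\int_\Omega|u|^{p-2}u\phi=0\,.
\]

\begin{lem}\label{lem:secant}
Let $z_n\to z$ and $z_n'\to z$ in $\cS$, with $z_n\neq z_n'$ and $\omega_n'-\omega_n\in P$. Then, up to a subsequence,
\[
\frac{(\omega_n'-\omega_n,\,u_n'-u_n)}{d(z_n,z_n')}
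\]
converges in $P\times L^2_{loc}(\cR_z)$ to a nonzero element of $T_z(P)$.
\end{lem}
\begin{proof}
Denote the quotient by $(\dot\omega_n,\phi_n)$. We may assume that $\dot\omega_n\to\dot\omega$. By Lemma~\ref{lem:comp}, applied to both $(z_n)$ and $(z_n')$, we may also assume that $(\phi_n)$ converges to some $\phi\in H_z$, and $((|u_n|+|u_n'|)^{p-2}\phi_n^2)$ is equi-integrable. Subtracting the two equations, we get
\begin{equation}\label{eq:diff}
\int_\Omega\bigl[A_n\nabla\phi_n\cdot\nabla\psi-c_n\phi_n\psi+E_n\cdot\nabla\psi+e_n\psi\bigr]=0
\end{equation}
for all $\psi\in W^{1,p}_0(\Omega)$. Here
\[
A_n=\int_0^1D_\xi a_{h_n}\bigl(x,(1-s)\nabla u_n+s\nabla u_n'\bigr)\,ds
\]
is comparable with $(|\nabla u_n|+|\nabla u_n'|)^{p-2}I$, while
\begin{gather*}
|c_n|\leq C(|u_n|+|u_n'|)^{p-2}\,,\\
|E_n|\leq C|\dot\omega_n||\nabla u_n'|^{p-1}\,,\qquad|e_n|\leq C|\dot\omega_n||u_n'|^{p-1}\,.
\end{gather*}
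These coefficients converge uniformly to those of $Q_z$ and of $\cB_z(\dot\omega,\cdot)$.

The sequences $(A_n\nabla\phi_n)$ and $(c_n\phi_n)$ are bounded in $L^2(\Omega)$. Their weak limits are identified on the compact subsets of $\cR_z$, which has full measure. So we can pass to the limit in \eqref{eq:diff} for $\psi\in C^\infty_c(\Omega)$, and the resulting equation extends to $H_z$ by density. In the same way, $\|u_n\|_p=\|u_n'\|_p$ yields $\int|u|^{p-2}u\phi=0$.

Finally, if $(\dot\omega,\phi)=0$, the choice $\psi=\phi_n$ in \eqref{eq:diff} gives $\|\phi_n\|_{z_n}+\|\phi_n\|_{z_n'}\to0$. This contradicts $|\dot\omega_n|+\|\phi_n\|_{z_n}+\|\phi_n\|_{z_n'}=1$.
\end{proof}

Let $\cX$ be a finite dimensional subspace of $C^k(\overline\Omega;\R^2)$. We say that $z$ is \emph{$\cX$-transversal} if the only $\psi\in N_z$ with $\cB_z(Y,\psi)=0$ for all $Y\in\cX$ is $\psi=0$.

\begin{lem}\label{lem:open}
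The nondegenerate points form an open subset of $\cS$, and so do the $\cX$-transversal points. For every compact $\cK\subseteq\cS$, there is $\cX$ such that all points of $\cK$ are $\cX$-transversal.
\end{lem}
\begin{proof}
Let $z_n\to z$ and $\psi_n\in N_{z_n}$ with $\|\psi_n\|_{z_n}=1$. As in the previous proof, a subsequence converges to some $\psi\in N_z\setminus\{0\}$, with
\[
\cB_{z_n}(Y,\psi_n)\to\cB_z(Y,\psi)\,,\qquad\int_\Omega|u_n|^{p-2}u_n\psi_n\to\int_\Omega|u|^{p-2}u\psi\,.
\]
If the $z_n$ are not $\cX$-transversal, choose $\psi_n$ so that the first sequence vanishes for all $Y\in\cX$. If they are degenerate, choose $\psi_n$ so that the second one vanishes. This shows that both complements are closed.

Since $N_z$ is finite dimensional, assertions $(a)$ and $(c)$ of Theorem~\ref{thm:cauchy} show that each $z$ is $\cX_z$-transversal for some $\cX_z$. By compactness, a finite sum of such spaces works for all of $\cK$.
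\end{proof}

\begin{prop}\label{prop:param}
Let $\cX\times\{0\}\subseteq P$, let $\omega_0$ be given and let $\cS_P$ be the set of $\cX$-transversal points with $\omega\in\omega_0+P$. Set $m=\dim P-1$. Then, for every $z\in\cS_P$:
\begin{itemize}
\item[$(a)$] we have $\dim T_z(P)=m$;
\item[$(b)$] there are a compact neighborhood $\mathcal N$ of $z$ in $\cS_P$ and a homeomorphism $\ell$ of $\mathcal N$ onto a compact subset of $\R^m$ such that
\[
d(z',z'')\leq C|\ell(z')-\ell(z'')|\qquad\text{for all $z',z''\in\mathcal N$}\,.
\]
\end{itemize}
\end{prop}
\begin{proof}
The operator $(\dot\omega,\phi)\mapsto Q_z(\phi,\cdot)+\cB_z(\dot\omega,\cdot)$ is Fredholm of index $\dim P$, and it is surjective by transversality. Its kernel contains $(0,u)$, which does not satisfy the integral constraint. This proves $(a)$.

The coordinates of $\dot\omega$ and the functionals $\phi\mapsto\int\phi\eta$, with $\eta\in C^\infty_c(\cR_z)$, separate the points of $T_z(P)$. Choose $m$ of them which are independent on $T_z(P)$, and define $\ell(z')$ by applying them to $(\omega'-\omega_0,u')$. If the inequality in $(b)$ failed in every neighborhood of $z$, Lemma~\ref{lem:secant} would give a nonzero element of $T_z(P)$ on which these functionals all vanish. Finally, $\ell$ is continuous, and $\cS_P$ is locally compact by $(P)$ and Lemma~\ref{lem:open}.
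\end{proof}

For $h\in\cE$ and $\Lambda>1$, let $\cS_\Lambda(h)$ be the compact set of points $((h,\tau,\lambda),u)\in\cS$ with $1/\Lambda\leq\tau\leq\Lambda$ and $\lambda\leq\Lambda$. Let $\Sigma_\Lambda(h)$ be the set of the corresponding pairs $(\lambda,\tau\lambda)$.

\begin{thm}\label{thm:sard}
For every $\Lambda>1$, there is a dense set of $h\in\cE$ such that:
\begin{itemize}
\item[$(a)$] every point of $\cS_\Lambda(h)$ with $\tau=1$ is nondegenerate;
\item[$(b)$] we have $\mathcal H^1(\Sigma_\Lambda(h))<+\infty$.
\end{itemize}
\end{thm}
\begin{proof}
Fix $h_0\in\cE$ and set $\omega_0=(h_0,1,1)$. By Lemma~\ref{lem:open} and $(P)$, there are a space $\cX$ of dimension $m\geq1$ and a closed ball $\mathcal U\subseteq\cX$, centered at the origin, such that the compact set $\bigcup_{Y\in\mathcal U}\cS_\Lambda(h_0+Y)$ consists of $\cX$-transversal points. We show that $h=h_0+Y$ satisfies $(a)$ and $(b)$ for a.e. $Y\in\mathcal U$. By compactness, it is enough to consider one neighborhood $\mathcal N$ as in Proposition~\ref{prop:param}. On $K=\ell(\mathcal N)$, the parameter $\omega$ is a Lipschitz function of $y=\ell(z)$. Let $\Pi$ be a Lipschitz extension, to the whole Euclidean space, of the map $y\mapsto h-h_0\in\cX$.

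To prove $(a)$, take $P=\cX\times\{0\}\times\R$, so that $K\subseteq\R^m$. Let $K_1$ be the set of density points of $K$ at which $\Pi$ has an invertible differential. By Rademacher's theorem and the area formula \cite{EG}, the set $\Pi(K\setminus K_1)$ is negligible. Hence it suffices to show that $z=\ell^{-1}(y)$ is nondegenerate for every $y\in K_1$.

Given a unit vector $\xi\in\R^m$, there are $y_n\in K\setminus\{y\}$ with $y_n\to y$ and $(y_n-y)/|y_n-y|\to\xi$. If $z_n=\ell^{-1}(y_n)$, we have
\[
\|\Pi(y_n)-\Pi(y)\|_{C^1}\leq d(z,z_n)\leq C|y_n-y|\,,
\]
so that $d(z,z_n)$ is comparable with $|y_n-y|$. By Lemma~\ref{lem:secant}, some element of $T_z(P)$ has as its $\cX$-component a nonzero multiple of $D\Pi(y)\xi$. Hence the projection of $T_z(P)$ into $\cX$ is surjective. Since both spaces have dimension $m$, it is also injective. In particular, no $\phi\in N_z\setminus\{0\}$ satisfies $\int|u|^{p-2}u\phi=0$, that is, $N_z=\R u$.

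To prove $(b)$, take $P=\cX\times\R^2$, so that $K\subseteq\R^{m+1}$. By the coarea formula \cite{EG}, the set $K\cap\Pi^{-1}(Y)$ has finite $\mathcal H^1$ measure for a.e. $Y$. The same is then true of its image under the Lipschitz map $y\mapsto(\lambda,\tau\lambda)$.
\end{proof}

\section{Proof of the main results}\label{sect:proof}
\noindent\emph{Proof of Theorem~\ref{thm:main}.}
Throughout this proof $\tau=1$. Let $z$ be nondegenerate and let $((Y,0,\dot\lambda),\phi)\in T_z(P)$. Testing with $u$, we get
\begin{equation}\label{eq:had}
\dot\lambda=L_z(Y):=\frac{\cB_z(Y,u)}{\int_\Omega J_h|u|^p}\,.
\end{equation}
In particular, $Y=0$ implies $\dot\lambda=0$ and then $\phi=0$. By Lemma~\ref{lem:secant}, it follows that:
\begin{itemize}
\item[$(I)$] \emph{there are no sequences $z_n\to z$, $z_n'\to z$ with $z_n\neq z_n'$ and $h_n=h_n'$.}
\end{itemize}

Let $\mathcal O'_\Lambda$ be the set of $h$ such that all points $((h,1,\lambda),u)\in\cS$ with $\lambda\leq\Lambda$ are nondegenerate. It is open by $(P)$ and Lemma~\ref{lem:open}, and dense by Theorem~\ref{thm:sard}. If $h\in\mathcal O_\Lambda'$, these points are finitely many, by $(P)$ and $(I)$. Let $\mathcal O_\Lambda$ be the set of $h\in\mathcal O_\Lambda'$ whose eigenvalues in $[0,\Lambda]$ are simple.

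Suppose that $h_n\to h\in\mathcal O'_\Lambda$ and that each $h_n$ has a nonsimple eigenvalue $\mu_n\leq\Lambda$, with normalized eigenfunctions $u_n\neq\pm u_n'$. Up to a subsequence, the corresponding points converge to points $z,z'$ with the same eigenvalue $\lambda$. By $(I)$ we have $u\neq\pm u'$. Hence $h\notin\mathcal O_\Lambda$, and this proves that $\mathcal O_\Lambda$ is open.

To prove the density, fix $h\in\mathcal O_\Lambda'$. If $z,z'$ correspond to nonproportional eigenfunctions of the same eigenvalue, then $L_z\neq L_{z'}$. Otherwise, normalize the two eigenfunctions in $L^p(h(\Omega))$ and take a boundary arc on which neither gradient vanishes. By $(c)$ of Theorem~\ref{thm:cauchy}, the normal derivatives agree there up to the sign, which contradicts $(b)$ of the same theorem. So we can choose $Y$ such that $L_z(Y)\neq L_{z'}(Y)$ for each of the finitely many such pairs with $\lambda\leq\Lambda$.

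Assume that $h_n=h+t_nY\notin\mathcal O_\Lambda$ for some $t_n\to0^+$. Then we obtain $\mu_n$, $\lambda$, $z$ and $z'$ as above. Apply Lemma~\ref{lem:secant}, with $P=\R Y\times\{0\}\times\R$, to the secants from $z$ and to those from $z'$. By \eqref{eq:had} and the observation following it, a subsequence of $(\mu_n-\lambda)/t_n$ converges both to $L_z(Y)$ and to $L_{z'}(Y)$, which is impossible. Hence $h+tY\in\mathcal O_\Lambda$ for all small $t>0$.

Finally, the spectrum is unbounded \cite{GP}, and the last assertion follows.
\qed

\bigskip\noindent\emph{Proof of Theorem~\ref{thm:fucik}.}
For integers $\Lambda,n\geq2$, consider the set of $h$ such that $\Sigma_\Lambda(h)$ can be covered by finitely many open discs whose radii satisfy $\sum_ir_i^{1+1/n}<1/n$. This set is open by $(P)$ and dense by Theorem~\ref{thm:sard}. If $h$ belongs to all these sets, then $\Sigma(h(\Omega))\cap\,]0,+\infty[^2$ has Hausdorff dimension at most one.

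If $\min\{\lambda_+,\lambda_-\}\leq0$, a nontrivial solution has constant sign. Then $(\lambda_+,\lambda_-)$ lies on one of the lines $\{\lambda_\pm=\lambda_1\}$ (see \cite{Li}). Since these two lines are contained in $\Sigma(h(\Omega))$, the dimension is exactly one.
\qed

\bigskip\noindent\emph{Proof of Theorem~\ref{thm:degree}.}
We transport everything to $h(\Omega)$ and use the degree for maps of class $(S)_+$ (see \cite{Sk}). Let $\lambda$ be an eigenvalue, let $\pm u$ be its eigenfunctions with $\|u\|_p=1$ and let $z$ be the corresponding nondegenerate point. Choose $\varepsilon>0$ so that $[\lambda-\varepsilon,\lambda+\varepsilon]$ contains no other eigenvalue, and set
\begin{gather*}
\theta(t)=\max\{-1,\min\{2t-2,1\}\}\,,\\
\mathcal G(v)=-\Delta_pv-\bigl[\lambda+\varepsilon\,\theta(\|v\|_p^p)\bigr]|v|^{p-2}v\,.
\end{gather*}
The zeros of $\mathcal G$ are $0$ and $\pm u$. On a small ball, $\mathcal G$ is the operator associated with $\lambda-\varepsilon$. On a large ball, it is linearly homotopic to the one associated with $\lambda+\varepsilon$. Since $\mathcal G$ is odd, the difference of the two degrees is twice the index of $\mathcal G$ at $u$. We show that this index is odd.

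By Borsuk's theorem, it is enough to exclude the existence of $t_n\in[0,1]$ and $\phi_n\neq0$ with $\phi_n\to0$ in $W^{1,p}_0$ and
\begin{equation}\label{eq:borsuk}
\mathcal G(u+\phi_n)-t_n\mathcal G(u-\phi_n)=0\,.
\end{equation}
Suppose that they exist, with $t_n\to t$, and set
\[
d_n^2=\int(|\nabla u|+|\nabla\phi_n|)^{p-2}|\nabla\phi_n|^2\,,\qquad\hat\phi_n=\phi_n/d_n\,.
\]
By Lemma~\ref{lem:comp}, a subsequence of $(\hat\phi_n)$ converges to some $\phi\in H_z$, and $(|u|^{p-2}\hat\phi_n^2)$ is equi-integrable. The sequence $d_n^{-2/p}\phi_n=d_n^{1-2/p}\hat\phi_n$ is bounded in $W^{1,p}_0$ and tends to $0$ a.e. Hence
\[
\int|\phi_n|^{p-2}\hat\phi_n^2=\|d_n^{-2/p}\phi_n\|_p^p\to0\,.
\]

Subtract $(1-t_n)\mathcal G(u)=0$ from \eqref{eq:borsuk} and divide by $d_n$. The principal part becomes $-\dvg(A_n\nabla\hat\phi_n)$. Here $A_n$ is comparable with $(|\nabla u|+|\nabla\phi_n|)^{p-2}I$, and converges in $L^{p/(p-2)}$ to $1+t$ times the matrix of $Q_z$. Thus $(A_n\nabla\hat\phi_n)$ is bounded in $L^{p'}$, and Egorov's theorem identifies its weak limit on $\cR_z$. Passing to the limit, we get
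\[
Q_z(\phi,\psi)=2p\varepsilon\Bigl(\int|u|^{p-2}u\phi\Bigr)\Bigl(\int|u|^{p-2}u\psi\Bigr)\qquad\text{for all $\psi\in H_z$}\,.
\]
The choice $\psi=u$ gives $\int|u|^{p-2}u\phi=0$. Then $\phi\in N_z=\R u$, whence $\phi=0$. Testing the divided equation with $\hat\phi_n$, we now obtain $\int A_n\nabla\hat\phi_n\cdot\nabla\hat\phi_n\to0$. This contradicts the definition of $d_n$.
\qed

\begin{thebibliography}{99}
\bibitem{Al} \textsc{G.~Alessandrini}, Strong unique continuation for general elliptic equations in 2D, \textit{J. Math. Anal. Appl.} \textbf{386} (2012), 669--676.
\bibitem{An} \textsc{A.~Anane}, Simplicit\'e et isolation de la premi\`ere valeur propre du $p$-laplacien avec poids, \textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{305} (1987), 725--728.
\bibitem{AIM} \textsc{K.~Astala, T.~Iwaniec, and G.~Martin}, ``Elliptic partial differential equations and quasiconformal mappings in the plane'', Princeton University Press, Princeton, 2009.
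\bibitem{Bo} \textsc{V.~Bobkov}, Non-Ljusternik--Schnirelman eigenvalues of the pure $p$-Laplacian exist, arXiv:2604.01138 (2026).
\bibitem{BI} \textsc{B.~Bojarski and T.~Iwaniec}, $p$-harmonic equation and quasiregular mappings, \textit{Banach Center Publ.} \textbf{19} (1987), 25--38.
\bibitem{BF} \textsc{L.~Brasco and G.~Franzina}, A pathological example in nonlinear spectral theory, \textit{Adv. Nonlinear Anal.} \textbf{8} (2019), 707--714.
\bibitem{Co} \textsc{M.~J.~Colbrook}, Finiteness and exponential growth of full graph $p$-spectra, arXiv:2609.20291 (2026).
\bibitem{CD1} \textsc{M.~Colturato and M.~Degiovanni}, A Fredholm alternative for quasilinear elliptic equations with right-hand side measure, \textit{Adv. Nonlinear Anal.} \textbf{5} (2016), 177--203.
\bibitem{CD2} \textsc{M.~Colturato and M.~Degiovanni}, A jumping problem for quasilinear elliptic equations with right hand side measure, arXiv:2204.11271 (2022).
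\bibitem{CFG} \textsc{M.~Cuesta, D.~de~Figueiredo, and J.-P.~Gossez}, The beginning of the Fu\v{c}ik spectrum for the $p$-Laplacian, \textit{J. Differential Equations} \textbf{159} (1999), 212--238.
\bibitem{DS} \textsc{L.~Damascelli and B.~Sciunzi}, Regularity, monotonicity and symmetry of positive solutions of $m$-Laplace equations, \textit{J. Differential Equations} \textbf{206} (2004), 483--515.
\bibitem{Da} \textsc{E.~N.~Dancer}, Generic domain dependence for non-smooth equations and the open set problem for jumping nonlinearities, \textit{Topol. Methods Nonlinear Anal.} \textbf{1} (1993), 139--150.
\bibitem{dPM} \textsc{M.~del~Pino and R.~Man\'asevich}, Global bifurcation from the eigenvalues of the $p$-Laplacian, \textit{J. Differential Equations} \textbf{92} (1991), 226--251.
\bibitem{EG} \textsc{L.~C.~Evans and R.~F.~Gariepy}, ``Measure theory and fine properties of functions'', CRC Press, Boca Raton, 1992.
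\bibitem{FNSS} \textsc{S.~Fu\v{c}\'{\i}k, J.~Ne\v{c}as, J.~Sou\v{c}ek, and V.~Sou\v{c}ek}, ``Spectral analysis of nonlinear operators'', \textit{Lecture Notes in Mathematics}, \textbf{346}, Springer, Berlin, 1973.
\bibitem{GP} \textsc{J.~Garc\'{\i}a Azorero and I.~Peral Alonso}, Existence and nonuniqueness for the $p$-Laplacian: nonlinear eigenvalues, \textit{Comm. Partial Differential Equations} \textbf{12} (1987), 1389--1430.
\bibitem{HW} \textsc{P.~Hartman and A.~Wintner}, On the local behavior of solutions of non-parabolic partial differential equations, \textit{Amer. J. Math.} \textbf{75} (1953), 449--476.
\bibitem{HuW} \textsc{W.~Hurewicz and H.~Wallman}, ``Dimension theory'', Princeton University Press, Princeton, 1941.
\bibitem{Lb} \textsc{G.~M.~Lieberman}, Boundary regularity for solutions of degenerate elliptic equations, \textit{Nonlinear Anal.} \textbf{12} (1988), 1203--1219.
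\bibitem{Li} \textsc{P.~Lindqvist}, On the equation $\mathrm{div}(|\nabla u|^{p-2}\nabla u)+\lambda|u|^{p-2}u=0$, \textit{Proc. Amer. Math. Soc.} \textbf{109} (1990), 157--164.
\bibitem{Ma} \textsc{J.~J.~Manfredi}, $p$-harmonic functions in the plane, \textit{Proc. Amer. Math. Soc.} \textbf{103} (1988), 473--479.
\bibitem{Mi} \textsc{A.~M.~Micheletti}, Perturbazione dello spettro dell'operatore di Laplace, in relazione ad una variazione del campo, \textit{Ann. Scuola Norm. Sup. Pisa (3)} \textbf{26} (1972), 151--169.
\bibitem{Pi} \textsc{A.~Pistoia}, A generic property of the resonance set of an elliptic operator with respect to the domain, \textit{Proc. Roy. Soc. Edinburgh Sect. A} \textbf{127} (1997), 1301--1310.
\bibitem{Ra} \textsc{P.~H.~Rabinowitz}, Some global results for nonlinear eigenvalue problems, \textit{J. Funct. Anal.} \textbf{7} (1971), 487--513.
\bibitem{Sk} \textsc{I.~V.~Skrypnik}, ``Methods for analysis of nonlinear elliptic boundary value problems'', American Mathematical Society, Providence, 1994.
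\bibitem{St} \textsc{G.~Stampacchia}, Le probl\`eme de Dirichlet pour les \'equations elliptiques du second ordre \`a coefficients discontinus, \textit{Ann. Inst. Fourier (Grenoble)} \textbf{15} (1965), 189--258.
\bibitem{Ta} \textsc{P.~Tak\'a\v{c}}, On the Fredholm alternative for the $p$-Laplacian at the first eigenvalue, \textit{Indiana Univ. Math. J.} \textbf{51} (2002), 187--237.
\bibitem{To} \textsc{P.~Tolksdorf}, Regularity for a more general class of quasilinear elliptic equations, \textit{J. Differential Equations} \textbf{51} (1984), 126--150.
\bibitem{Uh} \textsc{K.~Uhlenbeck}, Generic properties of eigenfunctions, \textit{Amer. J. Math.} \textbf{98} (1976), 1059--1078.
\bibitem{VM} \textsc{E.~Villamor and J.~J.~Manfredi}, An extension of Reshetnyak's theorem, \textit{Indiana Univ. Math. J.} \textbf{47} (1998), 1131--1145.
\end{thebibliography}
\end{document}
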